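\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Exp}{\mathbf E}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\Ai}{Ai}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\mathsf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{A continuum of pfaffian limit laws for\\ symmetrized increasing subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the GSE, doubled GUE and GOE limits of symmetrized increasing
subsequence problems are the points $\kappa=0,\frac12,1$ of a continuum of
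distinct pfaffian point processes. Each is the limit of models with fixed
parameters, and its largest point is the limit of a longest increasing
subsequence. The family exists because the pfaffian Schur measure remains
positive far outside the Edrei--Thoma class.
\end{abstract}

\section*{Introduction}

In \cite{R}, Rains showed that for each symmetry class of \cite{BR1}, the set
$\{\lambda_j-j\}$ has determinantal or pfaffian correlation functions. For
Poissonized involutions, the partition $\lambda$ is distributed according to
the case $Z(z)=(1-\alpha z)^{-1}$ of
\[
P_{Z,t}(\lambda)=e^{-t^2/2-h_1t}\,\tau_\lambda(Z)\,s_\lambda(t),
\qquad
\tau_\lambda(Z)=\sum_{\mu'\text{ even}}s_{\lambda/\mu}(Z).
\]
Here a series $Z(z)=\sum h_kz^k$ with $h_0=1$ stands for the specialization
sending the complete symmetric functions to the $h_k$, and $s_\lambda(t)$ is
$t^{|\lambda|}$ divided by the product of the hook lengths. Borodin and Rains
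\cite{BoR} extended the pfaffian formula, as a formal identity, to every $Z$.

To obtain a probability measure, one ordinarily takes $Z$ to be Schur
positive. By the Edrei--Thoma theorem \cite{T}, this means that
$Z(z)=e^{\gamma z}\prod(1+\beta_iz)/(1-\alpha_iz)$. When all $\alpha_i\le1$,
the behavior of the longest rows as $t\to\infty$ is governed by the order of
the pole at $z=1$, which is an integer. Order $0$ gives the GSE law and order
$1$ the GOE law \cite{BR2}. The known laws lying between these, from those of
\cite{BR2,SI,BBCS} to the half-space directed landscapes of \cite{DZ}, are
crossovers: they appear when a parameter is tuned to within $t^{-1/3}$ of its
critical value. This leaves the question whether the limits that need no tuning
form a discrete list, like the symmetry classes themselves.

They do not. For a measurable function $\xi:[0,1]\to[0,1]$, set
\[
Z_\xi(z)=\exp\int_0^1\frac{z\,\xi(a)\,da}{1-az}.
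\]
The indicator of $[0,\alpha]$ gives the involution measure above. The constant
$\xi=\kappa$ gives $(1-z)^{-\kappa}$, which for $0<\kappa<1$ is not Schur
positive, since $s_{(1,1)}=\kappa(\kappa-1)/2$. We prove the following.
\begin{enumerate}
\item For every $\xi$, $P_{Z_\xi,t}$ is a probability measure
(Theorem \ref{thm:pos}).
\item Its first row is distributed as the longest increasing subsequence of an
explicit symmetric random point set (Theorem \ref{thm:lis}).
\item If $\xi(a)\to\kappa$ as $a\to1$, then the points
$(\lambda_j-j-2t)/t^{1/3}$ converge to a pfaffian process that depends only on
$\kappa$. The distribution function $G_\kappa$ of its largest point satisfies
\[
G_0=F_{\rm GSE},\qquad G_{1/2}(s)=F_{\rm GUE}(2^{-2/3}s)^2,\qquad
G_1=F_{\rm GOE},
\]
and for $0<\kappa\le1$,
\[
1-G_\kappa(s)\sim\frac{s^{3\kappa/2-9/4}}{4\sqrt\pi\,\Gamma(\kappa)}\,
e^{-\frac23s^{3/2}}\qquad(s\to\infty).
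\]
In the same range of $\kappa$, the pair correlation behaves like
$|x-y|^{2\kappa-1}$ at short distances (Theorem \ref{thm:kappa}).
\end{enumerate}
Thus the limits for fixed-point-free involutions, signed permutations and
involutions lie on one line of universality classes, along which the exponents
vary continuously. To our knowledge the other points of this line are new. (A
different interpolation between classical ensembles, by plasmas with two
species of particles, is studied in \cite{FS}.)

Section 1 proves positivity, by way of the boundary spin correlations of an
Ising chain. Section 2 puts the correlation kernel in the form used in
\cite{R} and extends it to singular $Z$. Section 3 constructs the increasing
subsequence problem. In Section 4 we find every edge limit of the measures
$P_{Z_\xi,t}$, even when $\xi$ depends on $t$; the limits are indexed by a
function rather than by finitely many parameters. Section 5 treats the
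scale-invariant cases. Our notation for symmetric functions is that of
\cite{M}.

\section{Positivity}

The Cauchy and Littlewood identities give
\begin{equation}\label{eq:gen}
\sum_\lambda\tau_\lambda(Z)s_\lambda(x)
=\prod_iZ(x_i)\prod_{i<j}(1-x_ix_j)^{-1},
\end{equation}
so formally $\sum_\lambda P_{Z,t}(\lambda)=1$. This sum converges absolutely,
and uniformly over all $Z$ whose power sums satisfy $|p_k|\le R^k$. Indeed, for
such $Z$ we have $\sum_{|\rho|=n}|s_\rho(Z)|^2\le R^{2n}$, while
$\sum_{|\rho|=n}s_\rho(t)^2=t^{2n}/n!$. Expanding $s_{\lambda/\mu}$ in Schur
functions, we find
\begin{equation}\label{eq:abs}
\sum_{|\lambda/\mu|=n}|s_{\lambda/\mu}(Z)|s_\lambda(t)
\le s_\mu(t)\sum_{|\rho|=n}|s_\rho(Z)|s_\rho(t)
\le s_\mu(t)\frac{(Rt)^n}{\sqrt{n!}}.
\end{equation}
For $Z_\xi$ we have $p_k=k\int_0^1a^{k-1}\xi(a)\,da\in[0,1]$.

The next lemma is one direction of the Markov--Krein correspondence \cite{K}.

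\begin{lem}\label{lem:mix}
For each $\xi$ there is a probability measure $\nu$ on $[0,1]$ such that
$Z_\xi(z)=\int(1-az)^{-1}\nu(da)$ on $\C\setminus[1,\infty)$.
\end{lem}

\begin{proof}
Put $\alpha_k=k/n$, $\theta_k=\int_{\alpha_{k-1}}^{\alpha_k}\xi$, and
\begin{equation}\label{eq:Zn}
Z_n(z)=\prod_{k=1}^n\frac{1+(\theta_k-\alpha_k)z}{1-\alpha_kz}.
\end{equation}
This is the series attached to the indicator of
$\bigcup_k[\alpha_k-\theta_k,\alpha_k]$, so $Z_n\to Z_\xi$ off $[1,\infty)$.
The zeros $\alpha_k-\theta_k$ of $s^{-1}Z_n(1/s)$ interlace its poles
$\alpha_0,\dots,\alpha_n$. The residues are therefore nonnegative, with sum
$1$. This proves the lemma for $Z_n$, and we take a weak limit of the measures.
\end{proof}

The next lemma is a case of Johnson's theorem \cite{J} on convex kernels. We
include a short proof that exhibits the pfaffian as a boundary correlation of a
ferromagnetic Ising chain; compare \cite{LSM,GBK}, and \cite{CHM} for the role
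of Jacobi matrices.

\begin{lem}\label{lem:ising}
Let $f$ be an odd function with $f(x)=\sum_{i=1}^rw_ie^{-E_ix}$ for $x>0$,
where $w_i>0$ and the $E_i>0$ are distinct. Then
$\pf(f(x_k-x_j))_{j,k}\ge0$ whenever $x_1<\dots<x_{2n}$.
\end{lem}

\begin{proof}
Assume $\sum w_i=1$. The measure with masses $w_i/2$ at $\pm E_i$ is the
spectral measure, at the first basis vector, of a $2r\times2r$ Jacobi matrix
$J$. By symmetry $J$ has zero diagonal; let $b_1,\dots,b_{2r-1}>0$ be its
off-diagonal entries. In terms of the Pauli matrices on $(\C^2)^{\otimes r}$,
put
\[
\gamma_{2k-1}=\sigma^z_1\cdots\sigma^z_{k-1}\sigma^x_k,\qquad
\gamma_{2k}=\sigma^z_1\cdots\sigma^z_{k-1}\sigma^y_k.
\]
These are anticommuting Hermitian involutions. The matrix
\[
H=-\frac{\sqrt{-1}}2\sum_jb_j\gamma_j\gamma_{j+1}
=\frac12\sum_kb_{2k-1}\sigma^z_k+\frac12\sum_kb_{2k}\sigma^x_k\sigma^x_{k+1}
\]
is real symmetric, with nonnegative entries off the diagonal. Hence $e^{sH}$
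has nonnegative entries for $s\ge0$, and the largest eigenvalue of $H$ has a
nonnegative unit eigenvector $\Omega$.

We have $[H,\gamma_j]=\sqrt{-1}\,(b_j\gamma_{j+1}-b_{j-1}\gamma_{j-1})$, so on
the span of the $\gamma_j$, the map $[H,\cdot]$ is conjugate to $J$ by a
diagonal unitary matrix. Decomposing $\gamma_1$ into eigenvectors gives
$\gamma_1=\sum_i(d_i+d_i^*)$, where
\[
[H,d_i]=E_id_i,\qquad d_id_k+d_kd_i=0,\qquad d_id_k^*+d_k^*d_i=w_i1_{i=k}.
\]
Since $d_i$ raises eigenvalues of $H$, $d_i\Omega=0$. The operators
\[
\gamma(x)=e^{-xH}\gamma_1e^{xH}=\sum_i(e^{-E_ix}d_i+e^{E_ix}d_i^*)
\]
thus satisfy $\langle\Omega,\gamma(x)\gamma(y)\Omega\rangle=f(y-x)$ for $x<y$.
By Wick's formula, the pfaffian is
$\langle\Omega,\gamma(x_1)\cdots\gamma(x_{2n})\Omega\rangle$. This is a
positive multiple of
\[
\langle\Omega,\sigma^x_1e^{(x_2-x_1)H}\sigma^x_1\cdots
e^{(x_{2n}-x_{2n-1})H}\sigma^x_1\Omega\rangle,
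\]
in which every factor has nonnegative entries.
\end{proof}

To relate this to $\tau_\lambda$, put $h_k=0$ for $k<0$ and define
\begin{equation}\label{eq:f}
f(m)=\sum_{k\in\Z}(h_{k+1}h_{k+m}-h_kh_{k+m+1})
=[z^m]\,(z-z^{-1})Z(z)Z(z^{-1}).
\end{equation}
Let $n$ be even. For $\ell(\mu)\le n$ and $b_j=\mu_j-j$, the pfaffian
$\pf(1_{b_j=b_k+1}-1_{b_k=b_j+1})$ is $1$ if $\mu'$ is even and $0$ otherwise.
The Jacobi--Trudi identity and the Cauchy--Binet formula for pfaffians now
give, for $\ell(\lambda)\le n$ and $a_j=\lambda_j-j$,
\begin{equation}\label{eq:pf}
\pf\bigl(f(a_j-a_k)\bigr)_{j,k\le n}
=\sum_{\mu'\text{ even},\ \ell(\mu)\le n}s_{\mu/\lambda}(Z).
\end{equation}
As $n\to\infty$, this tends formally to
\begin{equation}\label{eq:skew}
\sum_{\mu'\text{ even}}s_{\mu/\lambda}(Z)
=\exp\Bigl(\sum_{k\ge1}\frac{p_k^2-p_{2k}}{2k}\Bigr)\tau_\lambda(Z),
\end{equation}
by the skew Littlewood identity \cite[I.5, Ex.~27]{M}.

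\begin{thm}\label{thm:pos}
If the $h_k$ are the moments of a probability measure $\nu$ on $[0,1]$, then
$\tau_\lambda(Z)\ge0$ for every $\lambda$. In particular, $P_{Z_\xi,t}$ is a
probability measure for every $\xi$ and every $t>0$.
\end{thm}

\begin{proof}
If $\nu$ is supported in $[0,r]$ with $r<1$, then for $m\ge1$, separating the
term $k=-1$ of \eqref{eq:f} gives
\begin{equation}\label{eq:cm}
f(m)=\iint b^{m-1}\Bigl(1+\frac{b(a-b)}{1-ab}\Bigr)\nu(da)\nu(db)
=\int b^{m-1}(1-b^2)Z(b)\,\nu(db).
\end{equation}
Since $\tau_\lambda$ is a polynomial in the $h_k$, we may assume that $\nu$ is
supported on finitely many points $\alpha_i\in(0,1)$. Then \eqref{eq:cm} and
Lemma \ref{lem:ising} show that \eqref{eq:pf} is nonnegative.

Moreover, $Z=\prod(1-c_iz)/\prod(1-\alpha_iz)$, with the $c_i$ interlacing the
$\alpha_i$. Each $s_{\mu/\lambda}(Z)$ is a polynomial with nonnegative
coefficients in the $\alpha_i$ and $-c_i$. The sum \eqref{eq:skew} is thus
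dominated by the same sum for $\prod(1+c_iz)/\prod(1-\alpha_iz)$, which
converges because all of the parameters lie in $(0,1)$. So \eqref{eq:skew}
holds numerically and is the limit of \eqref{eq:pf}. The exponential factor is
positive, and the theorem follows.
\end{proof}

\begin{rem}
By \eqref{eq:gen}, positivity survives multiplication of $Z$ by a Schur
positive series. In particular, $\tau_\lambda((1-z)^{-\kappa})\ge0$ for all
$\lambda$ and all real $\kappa\ge0$. The corresponding statement for
$s_\lambda$ holds only for integer $\kappa$.
\end{rem}

\section{Correlation functions}

For two specializations $X$ and $Z$, put $\Phi(z)=X(z)/X(1/z)$ and
\[
L_0(a)=[z^a]\frac{\Phi(z)}{(1-z^{-2})Z(1/z)},\qquad
L_1(a)=[z^a]\,z\Phi(z)Z(z),
\]
expanding $(1-z^{-2})^{-1}$ in powers of $1/z$. For $u,v\in\{0,1\}$, define
\begin{multline}\label{eq:K}
K_{uv}(a,b)=\sum_{l>0}\bigl(L_u(a+l)L_v(b+l+1)-L_u(a+l+1)L_v(b+l)\bigr)\\
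-uv\,f(a-b).
\end{multline}
For finite $S\subset\Z$, $K(S)$ is the matrix with $2\times2$ blocks $K(a,b)$,
$a,b\in S$.

\begin{thm}\label{thm:kernel}
Suppose that $Z$ is analytic and nonzero in the open unit disc, and that
$\sum|h_{k+1}-h_k|<\infty$. Take $X=e^{tz}$, computing $L_0$ on a circle
$|z|>1$ and $L_1$ on a circle $|z|<1$. Then
\[
P_{Z,t}(S\subset\{\lambda_j-j\})=\pf(K(S)).
\]
\end{thm}

The hypotheses hold for $Z_\xi$, since its coefficients decrease by Lemma
\ref{lem:mix}. As a formal identity, the theorem is in substance
\cite[Theorem 3.3]{BoR}. We derive the form we need by the method of \cite{R}.

\begin{proof}
Theorem 1.1 of \cite{R} states the following. Let $n$ be even, let $\epsilon$
be antisymmetric, and suppose that
$M_{jk}=\sum_{a,b}\phi_j(a)\epsilon(a,b)\phi_k(b)$, $1\le j,k\le n$, has an
inverse $N$. Then the normalized weights
$\det(\phi_j(a_k))\pf(\epsilon(a_j,a_k))$ on $n$-element sets have pfaffian
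correlation functions, with kernel
\[
\sum_{j,k}\phi^u_j(a)N_{kj}\phi^v_k(b)-uv\,\epsilon(a,b),
\]
where $\phi_j^0=\phi_j$ and $\phi^1_j(a)=\sum_b\epsilon(a,b)\phi_j(b)$.

We first work formally, grading both $X$ and $Z$. Take $\phi_j(a)=[z^{a+j}]X$
and $\epsilon(a,b)=f(a-b)$. By \eqref{eq:pf} and \eqref{eq:skew}, the weights
become proportional to $\tau_\lambda(Z)s_\lambda(X)$ as $n\to\infty$. The
matrix $M$ is the leading $n\times n$ block of $TET^\tr$, where
\[
T_{jk}=[z^{k-j}]X(z)Z(z),\qquad E_{jk}=[z^{k-j}](z-z^{-1})\qquad(j,k\ge1).
\]
Extend $N$ by zeros and put $W=T^\tr NT$. Then $EW=T^{-1}(TET^\tr N)T$. Since
$T^{\pm1}$ is upper triangular with $(j,k)$ entry of degree $k-j$, the $(j,k)$
entry of $EW-I$ has degree greater than $n-j$ for $j,k\le n$. Thus
\[
W_{j+1,k}-W_{j-1,k}\to1_{j=k},\qquad W_{0,k}=0.
\]
Together with antisymmetry, this determines the limit of $W$: for $j<k$,
$W_{kj}$ tends to $1$ if $j$ is odd and $k$ is even, and to $0$ otherwise.
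Next,
\[
\sum_j(T^{-1})_{lj}\phi_j(a)=[z^{a+l}]\frac{\Phi(z)}{Z(1/z)}
=L_0(a+l)-L_0(a+l+2),
\]
and convolution with $f$ takes $L_0$ to $L_1$. The sum over the even index
telescopes, and leaves \eqref{eq:K}.

Now specialize to $e^{rtz}$ and $Z(rz)$. Both sides are analytic for $|r|<1$,
so they agree there. As $r\uparrow1$, the left side converges by
\eqref{eq:abs}. On the right, $L_0(a)=O(2^{-a})$ uniformly in $r$, and in terms
of Bessel functions,
\[
L_1(a)=r^{a-1}\widetilde L(a),\qquad
\widetilde L(a)=\sum_jh_{a-1-j}\,r^{-j}J_j(2rt).
\]
For $\frac12\le r\le1$, $\widetilde L$ is uniformly bounded, and its
differences $\Delta\widetilde L$ are dominated by a fixed summable sequence.
The summand of $K_{11}$ is $r^{a+b+2l-1}$ times
\[
\widetilde L(a+l)\Delta\widetilde L(b+l)
-\Delta\widetilde L(a+l)\widetilde L(b+l),
\]
and the sum defining $f$ has the same form, with $h$ in place of
$\widetilde L$. Dominated convergence completes the proof.
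\end{proof}

Since $(1-z)Z(z)$ is continuous on the closed disc, the same limit in
\eqref{eq:f} gives
\begin{equation}\label{eq:four}
f(m)=\frac1\pi\int_{-\pi}^\pi|Z(e^{i\theta})|^2\sin\theta\,\sin m\theta\,d\theta.
\end{equation}
For $Z=Z_\xi$, the limit of \eqref{eq:cm} shows that $f(m)\ge0$ for $m\ge1$.

\section{The increasing subsequence problem}

Let a word in the alphabet $[0,1]$ grow from the empty word during the time
interval $[0,t]$. Write $R(s)$ for the first row of its Schensted tableau at
time $s$. Appending a letter $a$ adds $a$ to $R$, and removes the least entry
of $R$ greater than $a$ if there is one. Letters are appended as follows:
\begin{itemize}
\item new letters arrive at rate $\xi(a)\,da$;
\item each distinct letter $a$ now in $R$ is repeated at rate $a$.
\end{itemize}
For each letter $a$ appended at time $s$, place a point at $(s,a-1)$. Add an
independent Poisson process of intensity $1$ in the triangle $0<y<x<t$, and
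then add the reflections of all these points in the diagonal. Let $\cL(\xi,t)$
be the length of the longest sequence of the resulting points that is weakly
increasing in both coordinates.

\begin{thm}\label{thm:lis}
$\cL(\xi,t)$ is distributed as $\lambda_1$ under $P_{Z_\xi,t}$.
\end{thm}

\begin{proof}
No increasing sequence meets both the word and its reflection, so by symmetry
we may discard the latter. Then $\cL=\max_s(|R(s)|+Y(s))$, where $Y(s)$ is the
length of the longest increasing sequence in $(s,t]\times(0,t]$. Thus the word
enters only through the process $|R(s)|$.

Consider first the alphabet $1,\dots,n$, with $k$ appended at rate $\alpha_k$
when it is in $R$, and at rate $\theta_k$ when it is not. We claim that for all
nonnegative rates, the theorem holds with the series \eqref{eq:Zn}. Let $g_k$
be the multiplicity of $k$ in $R$. Every letter increases
$\sum_k(g_1+\dots+g_k)$, so at most $nl$ letters are appended on the event
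$\cL\le l$. The density of a trajectory is a monomial in the rates times the
exponential of a linear function of them. Hence $\Pr(\cL\le l)$ is an entire
function of the rates. So is $P_{Z_n,t}(\lambda_1\le l)$, by \eqref{eq:abs}. We
may therefore assume that $\alpha_k>0$ and $\beta_k:=\theta_k-\alpha_k>0$.

Introduce a second word, on the alphabet $1<1'<\dots<n<n'$. The letters $k$ and
$k'$ arrive in independent Poisson streams of rates $\alpha_k$ and $\beta_k$,
and an increasing subsequence may not repeat a primed letter. Thus $k$ bumps
the least entry $>k$ from the first row, while $k'$ bumps the least entry
$\ge k'$. Let $e_k\in\{0,1\}$ be the multiplicity of $k'$ in the first row, and
let $g_k$ be the total multiplicity of $k$ and $k'$.

We check, as in \cite{RP}, that $g$ is the same Markov chain as before. The
point is that given the history of $g$, the $e_k$ with $g_k>0$ are independent,
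taking the values $0,1$ with weights $\alpha_k,\beta_k$. This property is
preserved in each of the four possible situations.
\begin{itemize}
\item If $g_k=0$, then $g_k$ increases at rate $\theta_k$, and $e_k$ then has
the stated law.
\item If $g_k>0$, then $g_k$ increases at rate $\theta_k$ when $e_k=0$, and
cannot increase when $e_k=1$. The mean rate is $\alpha_k$, and afterwards $e_k$
again has the stated law.
\item While $g$ is constant and $g_k>0$, the state $e_k=0$ is lost at rate
$\theta_k$, and $e_k=1$ turns into $e_k=0$ at rate $\alpha_k$. Since
$-\theta_k\alpha_k+\alpha_k\beta_k=-\alpha_k^2$, both weights decay at the same
rate $\alpha_k$.
\item A bump by a smaller letter leaves $e_k$ unchanged unless $g_k$ becomes
$0$.
\end{itemize}

We may thus use the second word, placing each unprimed stream on a slightly
rising line and each primed stream on a slightly falling line. Rotate the
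picture by a half-turn and read the abscissae from bottom to top. We obtain a
Poissonized fixed-point-free involution with entries in $[0,t]$, followed by
independent Poisson samples. Those of rate $\alpha_k$ are in increasing order,
and those of rate $\beta_k$ are in decreasing order. The first row of the
insertion tableau of this sequence has length $\cL$.

Fixed-point-free involutions correspond to standard tableaux with even
columns. The tableau of the involution therefore has density $e^{-t^2/2}$ with
respect to Lebesgue measure on tableaux with even columns and entries in
$[0,t]$. Inserting an increasing (decreasing) sequence is a bijection onto
tableaux with a marked outer horizontal (vertical) strip \cite[\S1.1]{F}. It
only permutes the entries, so it preserves Lebesgue measure. By the branching
rule, the final tableau has density
$e^{-t^2/2-t\sum\theta_k}\tau_\lambda(Z_n)$ on tableaux of shape $\lambda$.
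These have volume $s_\lambda(t)$, and $h_1=\sum\theta_k$. This proves the
claim.

Finally, choose $\alpha_k,\theta_k$ as in Lemma \ref{lem:mix}, and couple the
original word to the word on $1,\dots,n$ by $a\mapsto\lceil na\rceil$. As long
as distinct entries of $R$ have distinct images, the coupling fails at rate at
most $2|R|/n$. Since $\Exp|R(s)|\le e^s$, it fails before time $t$ with
probability $O(1/n)$. Letting $n\to\infty$ and using \eqref{eq:abs} gives the
theorem.
\end{proof}

\begin{rem}
That a pair of Schur parameters can still define a Markov chain when one of
them is negative is familiar from the generalized TASEP; see \cite{KPS}. The
theorem concerns only the first row. We do not claim that the other rows of
$\lambda$ are the Greene invariants of this point set.
\end{rem}

\section{The edge limit}

For a measurable function $\eta:(0,\infty)\to[0,1]$, and
$\zeta\notin(-\infty,0]$, put
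\[
\Psi(\zeta)=\exp\int_0^\infty\eta(s)\Bigl(\frac1{s+\zeta}-\frac1{s+1}\Bigr)ds.
\]
Define
\[
u_0(x)=\frac1{2\pi i}\int e^{\zeta^3/3-x\zeta}\frac{d\zeta}{2\zeta\Psi(\zeta)},
\qquad
u_1(x)=\frac1{2\pi i}\int e^{\zeta^3/3-x\zeta}\Psi(-\zeta)\,d\zeta,
\]
along the upward contours $\zeta=v+|k|/2+ik$, $k\in\R$, with $v=1$ and $v=-1$
respectively. Set
\[
S_{ij}(x,y)=\int_0^\infty\bigl(u_i(x+s)u_j'(y+s)-u_i'(x+s)u_j(y+s)\bigr)ds.
\]
We shall see that there is a positive measure $m$ on $[0,\infty)$ with
\begin{equation}\label{eq:m}
\int e^{-sx}m(dx)=\frac{2s}\pi\int_\R\frac{k^2|\Psi(ik)|^2}{(s^2+k^2)^2}\,dk
\qquad(s>0).
\end{equation}
Finally, regard $S$ as an antisymmetric matrix indexed by pairs $(x,i)$. Let
$Q_{r,j}(x_1,\dots,x_{2r+j})$ be the pfaffian of its restriction to
\[
(x_1,0),\dots,(x_{2r},0),\ (x_{2r+1},0),(x_{2r+1},1),\dots,
(x_{2r+j},0),(x_{2r+j},1),
\]
divided by $\prod_{i\le r}(x_{2i-1}-x_{2i})$. This quotient is continuous.

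\begin{thm}\label{thm:edge}
For every $\eta$ there is a point process $\cA_\eta$ on $\R$ such that, for all
bounded continuous $g$ with support bounded below,
\begin{multline}\label{eq:fred}
\Exp\prod_{x\in\cA_\eta}(1+g(x))\\
=\sum_{r,j\ge0}\frac1{r!\,j!}\int Q_{r,j}(x)\prod_{i\le2r+j}g(x_i)
\prod_{i\le r}m\bigl(d(x_{2i-1}-x_{2i})\bigr)\,dx_{2i}\prod_{i>2r}dx_i.
\end{multline}
It almost surely has a largest point, whose distribution is continuous.

Suppose that the functions $\eta_t(s)=\xi_t(\exp(-st^{-1/3}))$ converge
weak-$*$ to $\eta$ as $t\to\infty$. Then under $P_{Z_{\xi_t},t}$, the points
$(\lambda_j-j-2t)/t^{1/3}$ converge in distribution to $\cA_\eta$, and
$(\cL(\xi_t,t)-2t)/t^{1/3}$ converges in distribution to its largest point.
\end{thm}

If $m(dx)=x\epsilon(x)\,dx$ for an odd function $\epsilon$, then
\eqref{eq:fred} is a Fredholm pfaffian in the sense of \cite[\S8]{R}, and
$\cA_\eta$ is the pfaffian process with kernel
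\[
\begin{pmatrix}
S_{00}(x,y)&S_{01}(x,y)\\ S_{10}(x,y)&S_{11}(x,y)-\epsilon(x-y)
\end{pmatrix}.
\]
The form \eqref{eq:fred} also allows $m$ to have an atom at $0$, which
corresponds to double points.

\begin{proof}
Every $\eta$ is such a limit, since we may take $\eta_t=\eta$. Write
$\delta=t^{-1/3}$, $Z=Z_{\xi_t}$, $N=Z(e^{-\delta})$ and
$\Psi_t(\zeta)=Z(e^{-\delta\zeta})/N$. Fix $s_0\in\R$. Below, $t$ is large,
$x,y\ge s_0$, and constants may depend on $s_0$ but not on $t$.

\emph{Step 1: the function $\Psi_t$.} Substituting $a=e^{-\delta s}$, we find
\[
\log\Psi_t(\zeta)=\int_0^\infty\eta_t(s)
\Bigl(\frac\delta{e^{\delta(s+\zeta)}-1}-\frac\delta{e^{\delta(s+1)}-1}\Bigr)ds.
\]
For fixed $\zeta\notin(-\infty,0]$, the bracket is $O((1+s)^{-2})$, so it
converges in $L^1$. Thus $\Psi_t(\zeta)\to\Psi(\zeta)$. We need two bounds:
\begin{align}
|\Psi_t(\zeta)|&\le C\max(1,|\zeta|^{-1})
&&\text{if }\Re\zeta\ge-\tfrac12|\Im\zeta|,\ |\Re\zeta|\le\tfrac1{2\delta},\
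|\Im\zeta|\le\tfrac\pi\delta;\label{eq:up}\\
|\Psi_t(\zeta)|&\ge c|\zeta|^{-2}&&\text{if }\Re\zeta\ge1.\label{eq:low}
\end{align}
For $a\in[0,1]$ we have $1-ae^{-\delta}\asymp1-a+\delta$. In the first region,
$|1-ae^{-\delta\zeta}|\ge c(1-a+\delta|\zeta|)$. In the second,
\[
\Re\frac1{1-ae^{-\delta\zeta}}\ge\frac{1-ae^{-\delta}}{(1-a+\delta|\zeta|)^2}
\ge\frac{c|\zeta|^{-2}}{1-ae^{-\delta}}.
\]
Both bounds follow on integrating against the measure of Lemma \ref{lem:mix}.

\emph{Step 2: the measure $m$.} Let $m_t$ have mass $nf(n)/N^2\ge0$ at
$n\delta$, for each $n\ge1$. By \eqref{eq:four},
\[
\int e^{-sx}m_t(dx)=\frac1{2\pi}\int_{-\pi}^\pi
\frac{|Z(e^{i\theta})|^2}{N^2}\,
\frac{\sin^2\theta\,\sinh s\delta}{(\cosh s\delta-\cos\theta)^2}\,d\theta.
\]
Put $\theta=\delta k$. By \eqref{eq:up} and dominated convergence, this tends
to the right side of \eqref{eq:m} for every $s>0$. Hence $m$ exists, and
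$e^{-sx}m_t\to e^{-sx}m$ weakly for every $s>0$.

\emph{Step 3: the functions $L_0$ and $L_1$.} With $a=2t+x/\delta$ and
$z=e^{\delta\zeta}$, we have $L_0(a)=N^{-1}u_{0,t}(x)$ and
$L_1(a)=\delta Nu_{1,t}(x)$, where
\begin{align*}
u_{0,t}(x)&=\frac1{2\pi i}\int e^{\vartheta(\zeta)-x\zeta}
\frac{\delta\,d\zeta}{(1-e^{-2\delta\zeta})\Psi_t(\zeta)},\\
u_{1,t}(x)&=\frac1{2\pi i}\int e^{\vartheta(\zeta)-x\zeta}
e^{\delta\zeta}\Psi_t(-\zeta)\,d\zeta,
\end{align*}
and $\vartheta(\zeta)=2t(\sinh\delta\zeta-\delta\zeta)\to\zeta^3/3$. We use the
contours
\[
\zeta=\min\bigl(v+|k|/2,\ 1/(2\delta)\bigr)+ik,\qquad|k|\le\pi/\delta,
\]
with $v=1$ for $u_{0,t}$ and any $v\in[-1,0)$ for $u_{1,t}$. These integrals
define $u_{0,t}$ and $u_{1,t}$ for all real $x$.

On the contours, $\Re\vartheta\le C-c|k|^3$. To see this, write
$\delta\zeta=\sigma+i\theta$, so that
$\Re\vartheta=2t(\sinh\sigma\cos\theta-\sigma)$. For $|k|\le10$ this is
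bounded. For $|k|\ge10$, either $0.4|\theta|\le\sigma\le0.6|\theta|$ with
$\sigma\le\frac12$, or $\sigma=\frac12$ and $|\theta|\ge0.8$. In both cases
$\sinh\sigma\cos\theta-\sigma\le-c|\theta|^3$.

Step 1 and dominated convergence now show that $u_{i,t}\to u_i$ locally
uniformly, with all derivatives. Moreover,
\begin{equation}\label{eq:u}
|u_{0,t}^{(p)}(x)|\le Ce^{-x},\qquad
|u_{1,t}^{(p)}(x)|\le C(1+|x|)^{-p}\qquad(p=0,1,2).
\end{equation}
The first bound holds because $\Re\zeta\ge1$. For the second we may assume
$x\ge1$, and we take $v=-1/x$. Then $|\zeta|\asymp x^{-1}+|k|$,
$|e^{-x\zeta}|\le e^{1-x|k|/(2\pi)}$, and $|\Psi_t(-\zeta)|\le Cx$ by
\eqref{eq:up}. The integral is therefore $O(x^{-p})$.

\emph{Step 4: the kernel.} Put
\[
S^t_{ij}(x,y)=\delta\sum_{l>0}\bigl(u_{i,t}(x+l\delta)Du_{j,t}(y+l\delta)
-Du_{i,t}(x+l\delta)u_{j,t}(y+l\delta)\bigr),
\]
where $Du(x)=(u(x+\delta)-u(x))/\delta$. Then
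\[
K_{00}=N^{-2}S^t_{00},\qquad K_{01}=\delta S^t_{01},\qquad
K_{11}=\delta^2N^2S^t_{11}-f.
\]
For $i=j=1$, write the summand as
\[
u(x')\bigl(Du(y')-Du(x')\bigr)-Du(x')\bigl(u(y')-u(x')\bigr),
\]
with $x'=x+l\delta$ and $y'=y+l\delta$. By \eqref{eq:u}, this is at most
$C|x-y|(1+l\delta)^{-2}$ in absolute value. The other summands decay
exponentially in $l\delta$. Hence for $p,q\in\{0,1\}$,
\begin{equation}\label{eq:S}
|\partial_x^p\partial_y^qS^t_{00}|\le Ce^{-x-y},\qquad
|\partial_x^pS^t_{01}|\le Ce^{-x},\qquad|S^t_{11}|\le C(1+|x-y|),
\end{equation}
and each of these quantities converges locally uniformly to its analogue for
$S$.

\emph{Step 5: the Fredholm series.} Let $g$ be supported in $[s_0,\infty)$. By
Theorem \ref{thm:kernel}, the generating functional of the rescaled points is
\[
\sum_{n\ge0}\frac1{n!}\sum_{a\in\Z^n}\pf(K(a_1,\dots,a_n))\prod_ig(x_i),
\]
provided that this converges for $|g|$. Expand each pfaffian in the entries
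$-f$. A term selects $r$ disjoint pairs of indices and leaves $j=n-2r$ single
indices, and this can be done in $n!/(2^rr!\,j!)$ ways. Each selected pair
$\{i,i'\}$ contributes a factor $f(a_i-a_{i'})$, and its two rows of type $1$
are deleted. The result is symmetric in $a_i,a_{i'}$ and vanishes when they are
equal, so we may order each pair at the cost of a factor $2^r$. We obtain
exactly the right side of \eqref{eq:fred}, with $S^t$ for $S$, with $m_t$ for
$m$, and with $\delta$ times counting measure on $\delta(\Z-2t)$ for Lebesgue
measure.

In $Q^t_{r,j}$, replace the row and column $(x_{2i},0)$ by their divided
differences with $(x_{2i-1},0)$, for each $i\le r$. This removes the
denominator. Since $x_{2i}\le x_{2i-1}$, \eqref{eq:S} bounds each entry by $C$
times the product of a row weight and a column weight, where $(x,0)$ has weight
$e^{-x}$ and $(x,1)$ has weight $1+|x|$. Hadamard's inequality gives
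\[
|Q^t_{r,j}(x)|\le C^{r+j}(r+j)^{(r+j)/2}\prod_ie^{-x_i/2}.
\]
By Steps 2 and 4, each term of the series converges to the corresponding term
of \eqref{eq:fred}. The terms are dominated by
$C_g^{r+j}(r+j)^{(r+j)/2}/(r!\,j!)$, which is summable. So the generating
functionals converge.

The expected number of rescaled points in an interval $I\subset[s_0,\infty)$ is
at most $C\int_Ie^{-x}dx+o(1)$. The processes are therefore tight, and no point
escapes to $+\infty$. They converge to a process $\cA_\eta$ that satisfies
\eqref{eq:fred} and has no fixed atoms, and
\[
\Pr(\lambda_1\le2t+st^{1/3})\to\Pr(\cA_\eta\cap(s,\infty)=\emptyset).
\]
The limit is continuous in $s$ and tends to $1$ at $+\infty$. Finally,
$\cL(\xi_t,t)\ge\cL(0,t)$, and $(\cL(0,t)-2t)/t^{1/3}$ is tight by \cite{BR2}.
By Theorem \ref{thm:lis}, the limit thus tends to $0$ at $-\infty$.
\end{proof}

\begin{rem}
By weak-$*$ compactness, every subsequential edge limit of the measures
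$P_{Z_{\xi_t},t}$ is some $\cA_\eta$. The GSE--GOE crossover of \cite{BR2}
corresponds to the indicator functions of half-lines $[w,\infty)$.
\end{rem}

\section{The scale-invariant cases}

The functions $\eta$ that are invariant under $\eta(s)\mapsto\eta(cs)$ are the
constants $\kappa\in[0,1]$. For these $\Psi(\zeta)=\zeta^{-\kappa}$, so $u_0$
and $u_1$ are fractional integrals of the Airy function. The integral
\eqref{eq:m} equals $c_\kappa s^{-2\kappa}$, where
$c_\kappa=\frac2\pi\Gamma(\frac32-\kappa)\Gamma(\frac12+\kappa)$. Thus
\[
m(dx)=\frac{c_\kappa}{\Gamma(2\kappa)}\,x^{2\kappa-1}dx\qquad(\kappa>0),
\]
while for $\kappa=0$, $m$ is the unit mass at $0$. Let $G_\kappa$ be the
distribution function of the largest point of $\cA_\kappa$. We normalize the
Tracy--Widom laws as in \cite{BR2}.

\begin{thm}\label{thm:kappa}
Let $\xi$ be fixed, with
$\varepsilon^{-1}\int_{1-\varepsilon}^1\xi\to\kappa$ as $\varepsilon\to0$. Then
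under $P_{Z_\xi,t}$, the points $(\lambda_j-j-2t)/t^{1/3}$ converge in
distribution to $\cA_\kappa$, and
\[
\Pr\bigl(\cL(\xi,t)\le2t+st^{1/3}\bigr)\to G_\kappa(s).
\]
The limits have the following properties.
\begin{enumerate}
\item[(a)] $G_0=F_{\rm GSE}$ and $G_1=F_{\rm GOE}$.
\item[(b)] $\cA_{1/2}$ is the union of two independent Airy point processes,
dilated by $2^{2/3}$. In particular, $G_{1/2}(s)=F_{\rm GUE}(2^{-2/3}s)^2$.
\item[(c)] For $0<\kappa\le1$, as $s\to\infty$,
\[
1-G_\kappa(s)\sim\frac{s^{3\kappa/2-9/4}}{4\sqrt\pi\,\Gamma(\kappa)}\,
e^{-\frac23s^{3/2}}.
\]
\item[(d)] For $0<\kappa\le1$ and all $x$ outside a discrete set, the two-point
function satisfies $\rho_2(x,y)\sim C_\kappa(x)|x-y|^{2\kappa-1}$ as $y\to x$,
with $C_\kappa(x)>0$.
\end{enumerate}
\end{thm}

\begin{proof}
The hypothesis gives $\int_0^R\eta_t\to\kappa R$ for every $R$. So
$\eta_t\to\kappa$ weak-$*$, and Theorem \ref{thm:edge} applies.

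(a) The choices $\xi=0$ and $\xi=1$ give $Z=1$ and $Z=(1-z)^{-1}$. These are
the involution measures with $\alpha=0$ and $\alpha=1$, whose first rows have
the limits $F_{\rm GSE}$ and $F_{\rm GOE}$ by \cite{BR2}.

(b) We use the following limiting case of an identity conjectured by Lee,
Rains and Warnaar and proved by Albion \cite{A}:
\[
\sum_\lambda\frac{\prod_{h\text{ odd}}h}{\prod_{h\text{ even}}h}\,s_\lambda(x)
=\prod_i(1-x_i^2)^{-1/2}\prod_{i<j}(1-x_ix_j)^{-1}.
\]
Here $\lambda$ ranges over partitions with empty $2$-core, and $h$ over the
hook lengths of $\lambda$. By \eqref{eq:gen}, the series
$Z^\circ=(1-z^2)^{-1/2}$ gives each such $\lambda$ a probability proportional
to $t^{|\lambda|}/\prod_{h\text{ even}}h^2$. Let $(\mu,\rho)$ be the
$2$-quotient, so that
\[
\{\lambda_j-j\}=\{2(\mu_j-j)\}\cup\{2(\rho_j-j)+1\}.
\]
The even hook lengths of $\lambda$ are twice the hook lengths of $\mu$ and
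$\rho$. Hence $\mu$ and $\rho$ are independent, with weights $s_\mu(t/2)^2$ and
$s_\rho(t/2)^2$. This is the measure for signed permutations. By \cite{BOO},
the points $(\mu_j-j-t)/(t/2)^{1/3}$ converge to the Airy point process. So
$P_{Z^\circ,t}$ has the edge limit described in (b).

Now put $Z^*=(1+z)Z^\circ=(1+z)^{1/2}(1-z)^{-1/2}$. Then
$\tau_\lambda(Z^*)=\sum\tau_\mu(Z^\circ)$, summed over $\mu$ such that
$\lambda/\mu$ is a vertical strip. By the Pieri rule, a sample of $P_{Z^*,t}$
is obtained from one of $P_{Z^\circ,t}$ by adding a random vertical strip. The
two measures therefore have the same edge limit. It remains to check that the
proof of Theorem \ref{thm:edge}, with $\xi=\frac12$, tolerates the extra factor
$(1+z)^{1/2}$.

The coefficients $h_{2k}=h_{2k+1}=4^{-k}\binom{2k}k$ of $Z^*$ decrease, so
Theorem \ref{thm:kernel} applies. By \eqref{eq:four},
\[
f(n)=\frac1\pi\int_0^\pi
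\bigl(\sin(n-1)\theta+2\sin n\theta+\sin(n+1)\theta\bigr)d\theta\ge0
\qquad(n\ge1).
\]
The extra factor in $\Psi_t$ tends to $1$. It is bounded above on all the
contours, and bounded below on the contour for $u_{0,t}$. The only other change
is that $L_1(a)$ acquires an integral along the cut $[-e^{1/2},-1]$, of size
\[
O\Bigl(\int_0^{1/2}\sigma^{1/2}e^{-a\sigma}d\sigma\Bigr)=O(a^{-3/2}).
\]
Since $N\asymp\delta^{-1/2}$, the resulting errors in $u_{1,t}$, summed over
all lattice points $x\ge s_0$, come to $O(\delta^{-1/2}t^{-1/2})=O(\delta)$. By
\eqref{eq:u}, they change each quantity in \eqref{eq:S} by $O(\delta)$ times
the bound stated there. So the edge limit of $P_{Z^*,t}$ is $\cA_{1/2}$.

(c) The saddle point at $\zeta=\sqrt x$ gives
$u_0(x)\sim\frac12x^{(\kappa-1)/2}\Ai(x)$. Substituting $\zeta=-p/x$ and using
Hankel's formula gives $u_1(x)\sim x^{\kappa-1}/\Gamma(\kappa)$ and
$u_1'(x)=O(x^{\kappa-2})$. By \eqref{eq:fred}, the one-point function is
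\[
S_{01}(x,x)=u_0(x)u_1(x)+2\int_x^\infty u_0u_1'
\sim\frac{x^{3\kappa/2-7/4}}{4\sqrt\pi\,\Gamma(\kappa)}\,e^{-\frac23x^{3/2}}.
\]
So the expected number of points above $s$ has the asymptotics claimed for
$1-G_\kappa(s)$. The two differ by at most the second factorial moment of that
number. Since $u_0$ and its derivatives are $O(e^{-0.6x^{3/2}})$, and
$Q_{1,0}$ and $Q_{0,2}$ each have two rows of type $0$, this moment is
$O(e^{-s^{3/2}})$.

(d) By \eqref{eq:fred},
\[
\rho_2(x,y)=Q_{0,2}(x,y)
+\frac{c_\kappa}{\Gamma(2\kappa)}\,Q_{1,0}(x,y)\,|x-y|^{2\kappa-1}.
\]
The first term is smooth and symmetric, and vanishes on the diagonal, so it is
$O((x-y)^2)$. The function $Q_{1,0}(x,x)=\int_x^\infty(u_0'^2-u_0u_0'')$ is
analytic. It is not identically zero, since $u_0$ is not an exponential, and it
is nonnegative because $\rho_2$ is.
\end{proof}

\begin{cor}
The laws $G_\kappa$, $0<\kappa\le1$, are pairwise distinct, even up to affine
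changes of variable.
\end{cor}

\begin{proof}
If $G_\kappa(s)=G_{\kappa'}(as+b)$, then comparing the terms $s^{3/2}$,
$s^{1/2}$ and $\log s$ in the logarithm of (c) gives $a=1$, $b=0$ and
$\kappa=\kappa'$.
\end{proof}

\begin{rem}
At $\kappa=0$ the points are bound in pairs. By (d), they attract for
$0<\kappa<\frac12$ and repel for $\kappa>\frac12$. In view of Lemma
\ref{lem:ising}, this is an analogue of the continuously varying surface
exponent found by Hilhorst and van Leeuwen \cite{HvL} in layered Ising models.
We have not classified all $Z$ for which every $\tau_\lambda(Z)$ is
nonnegative; the series $Z^\circ$ shows that there are others besides those
of Section 1.
\end{rem}

\begin{thebibliography}{99}

\bibitem{A} S.~P. Albion, Proof of some Littlewood identities conjectured by
Lee, Rains and Warnaar, arXiv:2108.12766.

\bibitem{BBCS} J. Baik, G. Barraquand, I. Corwin and T. Suidan, Pfaffian Schur
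processes and last passage percolation in a half-quadrant, \emph{Ann. Probab.}
46 (2018).

\bibitem{BR1} J. Baik and E.~M. Rains, Algebraic aspects of increasing
subsequences, \emph{Duke Math. J.} 109 (2001).

\bibitem{BR2} J. Baik and E.~M. Rains, The asymptotics of monotone subsequences
of involutions, \emph{Duke Math. J.} 109 (2001).

\bibitem{BOO} A. Borodin, A. Okounkov and G. Olshanski, Asymptotics of
Plancherel measures for symmetric groups, \emph{J. Amer. Math. Soc.} 13 (2000).

\bibitem{BoR} A. Borodin and E.~M. Rains, Eynard--Mehta theorem, Schur process,
and their Pfaffian analogs, \emph{J. Stat. Phys.} 121 (2005).

\bibitem{CHM} D. Chelkak, C. Hongler and R. Mahfouf, Magnetization in the
zig-zag layered Ising model and orthogonal polynomials, \emph{Ann. Inst.
Fourier} 74 (2024).

\bibitem{DZ} D. Dauvergne and L. Zhang, The directed landscape in half-space,
arXiv:2604.10020.

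\bibitem{FS} P.~J. Forrester and C.~D. Sinclair, A generalized plasma and
interpolation between classical random matrix ensembles, arXiv:1012.0597.

\bibitem{F} W. Fulton, \emph{Young Tableaux}, Cambridge University Press, 1997.

\bibitem{GBK} J. Groeneveld, R.~J. Boel and P.~W. Kasteleyn,
Correlation-function identities for general planar Ising systems,
\emph{Physica A} 93 (1978).

\bibitem{HvL} H.~J. Hilhorst and J.~M.~J. van Leeuwen, Nonuniversal and
anomalous surface critical behavior in an inhomogeneous semi-infinite Ising
model, \emph{Phys. Rev. Lett.} 47 (1981).

\bibitem{J} W. Johnson, Pfaffian positivity for convex kernels and optimal
matching bounds, arXiv:2610.24371.

\bibitem{K} S. Kerov, Interlacing measures, \emph{Amer. Math. Soc. Transl.
Ser. 2} 181 (1998).

\bibitem{KPS} A. Knizel, L. Petrov and A. Saenz, Generalizations of TASEP in
discrete and continuous inhomogeneous space, \emph{Comm. Math. Phys.} 372
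(2019).

\bibitem{LSM} E. Lieb, T. Schultz and D. Mattis, Two soluble models of an
antiferromagnetic chain, \emph{Ann. Physics} 16 (1961).

\bibitem{M} I.~G. Macdonald, \emph{Symmetric Functions and Hall Polynomials},
2nd ed., Oxford University Press, 1995.

\bibitem{R} E.~M. Rains, Correlation functions for symmetrized increasing
subsequences, arXiv:math/0006097.

\bibitem{RP} L.~C.~G. Rogers and J.~W. Pitman, Markov functions, \emph{Ann.
Probab.} 9 (1981).

\bibitem{SI} T. Sasamoto and T. Imamura, Fluctuations of the one-dimensional
polynuclear growth model in half-space, \emph{J. Stat. Phys.} 115 (2004).

\bibitem{T} E. Thoma, Die unzerlegbaren, positiv-definiten Klassenfunktionen
der abz\"ahlbar unendlichen, symmetrischen Gruppe, \emph{Math. Z.} 85 (1964).

\end{thebibliography}

\end{document}
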